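\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\RH}{\mathrm{RH}}
\newcommand{\KM}{\mathrm{KM}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mp}{Mp}

\title[Tautological rings of moduli of K3 surfaces]{Failure of duality for tautological rings of moduli of K3 surfaces}
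\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the tautological cohomology ring of the moduli space of quasi-polarized K3 surfaces of degree $2d$ is not Gorenstein for any $d$. The obstruction is a class of codimension $9$ attached to Ramanujan's cusp form $\Delta$, and its non-vanishing comes from the Rallis inner product formula. For almost all $d$, duality fails in codimension $10$ as well.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A basic question about the tautological ring of a moduli space is whether it satisfies Poincar\'e duality, that is, whether it is Gorenstein. For moduli of curves this was predicted by Faber and Pandharipande, and counterexamples were found in \cite{PT}, \cite{Ca} and \cite{Pi}. In this paper we answer the question for K3 surfaces of every degree.

Let $\cF_{2d}$ be the $19$-dimensional moduli space of complex quasi-polarized K3 surfaces of degree $2d$. Marian, Oprea and Pandharipande \cite{MOP} introduced the tautological subring $R^*(\cF_{2d})$ of its rational Chow ring. It contains the Hodge class $\lambda$, and it is generated by the Noether--Lefschetz loci (\cite{PY}; see \cite{BL} for the statement in cohomology). Van der Geer and Katsura \cite{GK} proved that $\lambda^{17}\neq0$, and Oprea and Pandharipande conjectured that the ring is one-dimensional in codimension $17$ and zero beyond (see \cite{CK}). The vanishing was proved in cohomology by Petersen \cite{Pe}. For $d=1$, Canning, Oprea and Pandharipande \cite{COP} computed the whole ring from the geometry of plane sextics. They found that the pairing into codimension $17$ has a one-dimensional kernel, which lies in codimension $9$. Their method requires an explicit model of the moduli space, and no such model is available for general $d$.

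Our results are stated in terms of the image $\RH^k\subset H^{2k}(\cF_{2d},\Q)$ of $R^k(\cF_{2d})$. Integration over a complete subvariety of dimension $17$ gives a functional $\epsilon$ on $H^{34}(\cF_{2d},\Q)$ with $\epsilon(\lambda^{17})>0$ (see \S\ref{SS:eps}). Put
\[N^k=\{x\in\RH^k\mid \epsilon(xy)=0\text{ for all }y\in\RH^{17-k}\}.\]
Let $\nu(d)\geq1$ be the number of positive integers $e$ with $e^2\mid d$.

\begin{thma}
For every $d\geq1$ we have
\[\dim N^9\ \geq\ \dim\RH^9-\dim\RH^8\ \geq\ \nu(d).\]
In particular, $\RH^*$ is not Gorenstein, and $R^*(\cF_{2d})$ is not Gorenstein with socle in codimension $17$.
\end{thma}

By \cite{COP}, both inequalities are equalities for $d=1$. Our second result shows that this case is not typical. The kernel can be large, and it is usually not confined to codimension $9$.

\begin{thmb}
There are constants $c,p_0>0$ with the following property. If $p_1,\dots,p_5$ are distinct primes greater than $p_0$, each dividing $d$ exactly once, then
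\[\dim N^9\geq c\,p_1\cdots p_5\quad\text{and}\quad\dim N^{10}\geq c\,p_1\cdots p_5.\]
In particular, $N^{10}\neq0$ for a set of $d$ of density one, and $\dim N^{10}\geq cd$ for infinitely many $d$.
\end{thmb}

\begin{Remark}
\begin{enumerate}
\item[(i)] The proof of Theorem A uses neither \cite{COP} nor the endoscopic classification. Theorem B uses the multiplicity formula of Gan and Ichino \cite{GI}, and therefore rests on Arthur's classification \cite{Ar}.
\item[(ii)] We obtain only lower bounds for the spaces $N^k$. The conjecture of Oprea and Pandharipande is neither used nor proved here, which is why the socle degree is specified in the statement about the Chow ring.
\end{enumerate}
\end{Remark}

Both theorems are proved by constructing tautological classes of codimension $9$ which are represented by \emph{primitive} square-integrable harmonic forms. These forms are Kudla--Millson lifts \cite{KM} of Siegel cusp forms of genus $9$ and weight $21/2$. For Theorem A we take the Ikeda--Yamana lift \cite{IY} of $\Delta$. Its theta lift to $\SO(19,2)$ is non-zero because the central value of $L(s,\Delta)$ is. At every prime this lift is fully induced from an unramified character, so it has vectors fixed by \emph{every} open compact subgroup. Thus one automorphic representation obstructs duality for all $d$ at once. For Theorem B we take cusp forms whose central $L$-value vanishes. Their lifts are cuspidal, and so the classes survive multiplication by $\lambda$.

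The use of the Rallis inner product formula to detect cohomology classes is due to Li \cite{Li}, and it was applied to the Kudla--Millson lift by Bruinier and Funke \cite{BF}. Bergeron, Li, Millson and Moeglin \cite{BLMM} described the cohomology of $\cF_{2d}$ by theta lifts in codimension at most $6$. Petersen and Tommasi \cite{PT} already used automorphic cohomology to disprove a Gorenstein property.

After fixing notation in \S\ref{S:not}, we reduce the two theorems in \S\ref{S:coh} to the existence of primitive harmonic forms with tautological classes. Such forms are attached to Siegel cusp forms in \S\ref{S:KM}. In \S\ref{S:Rallis} we prove their non-vanishing and deduce Theorems A and B. The local computations are collected in \S\ref{S:local}.

\section{Notation and definitions}\label{S:not}
\subsection{Lattices and groups}
Let $U$ be the hyperbolic plane and $E_8$ the positive definite root lattice. Put
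\[\Lambda_d=U^2\oplus E_8^2\oplus\langle 2d\rangle,\]
an even lattice of signature $(19,2)$ with quadratic form $Q(x)=\frac12(x,x)$. Define rational quadratic spaces
\[V_{17}=(E_8^2\oplus\langle2\rangle)_\Q,\qquad V_{19}=V_{17}\oplus U_\Q,\qquad V=V_{21}=V_{19}\oplus U_\Q.\]
They are split at every prime. The space $\Lambda_d\ot\Q$ is isometric to $V$ with its form multiplied by $d$. We may therefore regard every $\Lambda_d$ as a lattice in $V$ and work with the single group $G=\SO(V)$.

Let $\A$ be the adele ring of $\Q$. Let $K_p\subset G(\Q_p)$ be the stabilizer of $\Lambda_d\ot\Z_p$, and let $K\subset\prod_pK_p$ be the subgroup which acts by $\pm1$ on $\Lambda_d^\vee/\Lambda_d$. Let $D$ be the space of oriented negative planes in $V_\R$. The spinor norms of $K$ contain $\widehat\Z^\times$, so
\[X=G(\Q)\backslash D\times G(\A_f)/K\]
is connected. The Torelli theorem identifies $X$ with $\cF_{2d}$. Under this identification the connected special cycles, which are attached to the positive definite subspaces of $V$, are the Noether--Lefschetz loci (cf.\ \cite{BLMM}). Differential forms on $X$ are understood in the orbifold sense.

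We write $K_\infty=\SO(19)\times\SO(2)$, and $\mathfrak p=\C^{19}\ot\C^2$ for the complexified tangent space of $D$ at the base point.

\subsection{Theta lifts}
Let $\Mp_{18}$ be the metaplectic cover of the symplectic group of rank $9$. Let $\psi$ be the standard character of $\A/\Q$. Denote by $\omega_m$ the Weil representation of $\Mp_{18}(\A)\times\mathrm O(V_m)(\A)$ on $\cS(V_m(\A)^9)$, normalized so that positive definite spaces give holomorphic theta series. For a genuine irreducible cuspidal representation $\pi$ of $\Mp_{18}(\A)$, let $\Theta_m(\pi)$ be the span of the functions
\[\theta(\varphi,f)(h)=\int_{[\mathrm{Sp}_{18}]}\sum_{x\in V_m^9}\omega_m(g,h)\varphi(x)\,\overline{f(g)}\,dg\qquad(f\in\pi).\]

The local theta lift $\theta_m(\pi_v)$ is zero or irreducible. When it is non-zero, the map $\omega_{m,v}\to\pi_v\ot\theta_m(\pi_v)$ is unique up to a scalar (\cite{Ho}, \cite{GT}). Since $\mathrm O(V_m)=\SO(V_m)\times\{\pm1\}$, we regard all these lifts as representations of $\SO(V_m)$.

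We say that $\pi$ \emph{has weight $21/2$} if $\pi_\infty$ is the holomorphic discrete series with lowest type $\det^{21/2}$. Its infinitesimal character is then $(\frac{19}2,\frac{17}2,\dots,\frac32)$, and we fix a lowest weight vector $f_\infty$ of norm one.

\subsection{Induced representations}
Over $\Q_p$, let $\SO_m$ be the split group and $\one_m$ its trivial representation. If $\rho$ is a representation of $\GL_j(\Q_p)$ and $\sigma_0$ is one of $\SO_{m-2j}$, then $\rho\rtimes\sigma_0$ denotes the normalized parabolic induction to $\SO_m$.

We use the same notation for metaplectic groups. There $\rho$ is twisted by the genuine unitary character through which $\GL_j$ acts in the Weil representation of the form $x^2$. We write $\theta_m$ for the lift from any metaplectic group to the $m$-dimensional space in the Witt tower of $V\ot\Q_p$.

\section{Harmonic forms on the moduli space}\label{S:coh}
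\subsection{The functional $\epsilon$}\label{SS:eps}
The boundary of the Baily--Borel compactification $X^*$ has dimension one, and some multiple $a\lambda$ is very ample on $X^*$. Two general hyperplane sections therefore meet in a complete subvariety $Y\subset X$ of dimension $17$ (cf.\ \cite{GK}). Its class in $H^4(X,\Q)$ is $a^2\lambda^2$. We put $\epsilon(x)=\int_Yx$. Then $\epsilon(\lambda^{17})>0$.

\subsection{Primitive forms}
Let $\Omega$ be the invariant K\"ahler form representing $\lambda$, and let $\cH^k$ be the space of square-integrable harmonic $k$-forms on $X$.

\begin{lm}\label{L:Zucker}
The map $\cH^k\to H^k(X,\C)$ is bijective for $k\leq17$ and injective for $k=18$.
\end{lm}
\begin{proof}
By Zucker's conjecture, proved in \cite{Lo} and \cite{SS}, this is the restriction map $IH^k(X^*)\to H^k(X)$. The space $X$ is a rational homology manifold, and $X^*-X$ has codimension $18$. Hence the intersection complex maps to the direct image of $\C_X$ with a cone concentrated in degrees at least $18$. The lemma follows.
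\end{proof}

\begin{prop}\label{P:reduction}
Let $\cP\subset\cH^{18}$ be a space of primitive forms whose classes lie in $\RH^9\ot\C$.
\begin{enumerate}
\item We have $\dim N^9\geq\dim\RH^9-\dim\RH^8\geq\dim\cP$.
\item If $\cP$ consists of cusp forms, then also $\dim N^{10}\geq\dim\cP$.
\end{enumerate}
\end{prop}
\begin{proof}
The product with $\Omega$ maps $\cH^{16}$ injectively to $\cH^{18}$, and its image is pointwise orthogonal to the primitive forms. By Lemma \ref{L:Zucker}, the map
\[(\RH^8\ot\C)\oplus\cP\to\RH^9\ot\C,\qquad(y,\eta)\mapsto\lambda y+[\eta]\]
is therefore injective. Since $N^9$ is the kernel of a linear map from $\RH^9$ to the dual of $\RH^8$, we obtain (1).

Now let $\eta\in\cP$ be cuspidal. It is rapidly decreasing, so it defines a class $[\eta]_c\in H^{18}_c(X,\C)$ by \cite{Bo}. A primitive $18$-form in complex dimension $19$ satisfies $\Omega^2\wedge\eta=0$, and hence $\lambda^2[\eta]_c=0$. For $y\in H^{14}(X,\C)$ we find
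\[\epsilon(\lambda[\eta]\,y)=a^2\int_X\lambda^3[\eta]_c\,y=0.\]
Thus $\lambda[\eta]\in N^{10}\ot\C$. If $\eta\neq0$, then $\Omega\wedge\eta$ is a non-zero harmonic cusp form. Its class is non-zero because cuspidal cohomology injects into ordinary cohomology \cite{Bo}. This proves (2).
\end{proof}

\section{Kudla--Millson lifts}\label{S:KM}
Throughout this section, $\pi$ is an irreducible cuspidal representation of weight $21/2$.

\subsection{Square integrability}
\begin{lm}\label{L:L2}
We have $\Theta_{17}(\pi)=0$. The space $\Theta_{21}(\pi)$ consists of square-integrable forms, and of cusp forms if $\Theta_{19}(\pi)=0$. If it is non-zero, it is isomorphic to $\bigotimes_v\theta_{21}(\pi_v)$, and the global lifting map is the tensor product of the local ones.
\end{lm}
\begin{proof}
The first assertion follows from Proposition \ref{P:arch}(1). By Rallis' computation \cite{Ra}, the constant term of a lift to $V_m$ along the stabilizer of an isotropic $j$-plane is a lift of $\pi$ to $V_{m-2j}$, on which $\GL_j$ acts by $|\det|^9$.

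It follows that $\Theta_{19}(\pi)$ is cuspidal. It also follows that the only possibly non-zero constant term of $\Theta_{21}(\pi)$ is the one along the stabilizer of a line, and that this term vanishes if $\Theta_{19}(\pi)=0$. The square root of the modulus character of this parabolic subgroup is $|t|^{19/2}$. The normalized exponent is thus $-\frac12$, and Langlands' criterion gives square integrability. In particular $\Theta_{21}(\pi)$ is semisimple, and the last assertion follows from local Howe duality.
\end{proof}

\subsection{The test function}\label{SS:test}
Let $m\in\{19,21\}$ and fix a decomposition $V_{m,\R}=V_+\oplus V_-$ into definite subspaces. Since $\dim V_+\geq18$, we can choose a basis $u_1,\dots,u_9$ of an isotropic subspace of $V_+\ot\C$. Let $\varphi_0$ be the Gaussian on $V_{m,\R}^9$ and define
\begin{equation}\label{E:test}
\varphi_\infty(x_1,\dots,x_9)=\det\bigl((u_i,x_j)\bigr)^2\,\varphi_0(x_1,\dots,x_9).
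\end{equation}
The polynomial factor is pluriharmonic. In the Fock model, $\varphi_\infty$ is therefore a non-zero multiple of the same polynomial.

Now let $m=21$. The Kudla--Millson form $\varphi_\KM\in\mathrm{Hom}_{K_\infty}(\wedge^{18}\mathfrak p,\cS(V_\R^9))$ has weight $21/2$. Up to a non-zero constant, it is given in the Fock model by
\[\bigwedge_{j=1}^9\Bigl(\sum_{\alpha=1}^{19}z_{\alpha j}\,\xi_{\alpha1}\Bigr)\wedge\Bigl(\sum_{\alpha=1}^{19}z_{\alpha j}\,\xi_{\alpha2}\Bigr),\]
where $\{\xi_{\alpha\mu}\}$ is the standard basis of $\mathfrak p^*$ (see \cite{KM}). Let $e_1,e_2$ be the standard basis of $\C^2$. Evaluating this expression, we find that
\begin{equation}\label{E:KMvalue}
\varphi_\KM\Bigl(\bigwedge_{i=1}^9(u_i\ot e_1)\wedge\bigwedge_{i=1}^9(u_i\ot e_2)\Bigr)\in\C^\times\cdot\varphi_\infty.
\end{equation}

\subsection{Tautological classes attached to $\pi$}
\begin{prop}\label{P:lift}
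Suppose that $\sigma=\Theta_{21}(\pi)$ is non-zero. Then there is an injective linear map $w\mapsto\eta_w$ from $\sigma_f^K$ to $\cH^{18}$ such that every $\eta_w$ is primitive, has its coefficients in $\sigma$, and has its class in $\RH^9\ot\C$.
\end{prop}
\begin{proof}
Let $\ell:\omega_{21,\infty}\to\sigma_\infty$ be the local lifting map paired with $f_\infty$, and put $\eta_\infty=\ell\circ\varphi_\KM$. By \eqref{E:KMvalue} and Proposition \ref{P:arch}(3), $\eta_\infty$ is non-zero and $\sigma_\infty$ contains the $K_\infty$-type $(2,\dots,2)\boxtimes\one$. Let $\eta_w$ be the differential form $\eta_\infty\ot w$ on $X$.

By Lemma \ref{L:L2}, $\sigma_\infty$ is unitary. By \cite{Pr}, its infinitesimal character is $(\frac{19}2,\dots,\frac32,\frac12)$, which is that of the trivial representation. Kuga's lemma shows that $\eta_w\in\cH^{18}$.

Let $\mathfrak q$ be a $\theta$-stable parabolic subalgebra with Levi subgroup $\mathrm U(1)^9\times\SO(1,2)$ and nilradical $\mathfrak u$. Then $\dim(\mathfrak u\cap\mathfrak p)=18$, and the sum of the roots in $\mathfrak u\cap\mathfrak p$ is the highest weight of the above $K_\infty$-type. By \cite[Proposition 6.1]{VZ}, the restriction of $\sigma_\infty$ to the identity component is a sum of conjugates of $A_{\mathfrak q}$. Consequently $\mathrm{Hom}_{K_\infty}(\wedge^i\mathfrak p,\sigma_\infty)=0$ for $i<18$. The contraction of $\eta_\infty$ with $\Omega$ must then vanish, so $\eta_w$ is primitive.

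By averaging over $K$, we can write $\eta_w$ as a finite sum of forms $\theta(\varphi_\KM\ot\varphi_f,f)$ with $\varphi_f$ invariant under $K$. We now use the main theorem of \cite{KM}. For each $g\in\Mp_{18}(\A)$, the theta series of $\omega_{21}(g)(\varphi_\KM\ot\varphi_f)$ is a closed form on $X$. Its class is a linear combination of classes $\lambda^{9-r}[Z]$, where $Z$ is a special cycle of codimension $r\leq9$, and so it lies in $\RH^9\ot\C$.

By Fubini's theorem, a closed compactly supported form which annihilates $\RH^9$ also annihilates $\eta_w$. Poincar\'e duality gives $[\eta_w]\in\RH^9\ot\C$.
\end{proof}

\section{Rallis inner product formula and the failure of duality}\label{S:Rallis}
\subsection{The non-vanishing criterion}
Let $L(s,\pi)$ be the complete standard $L$-function of degree $18$ given by the doubling method \cite{Ya}. Its local factors have no zeros, and they have no poles in $\mathrm{Re}\,s>0$ at the places where $\pi$ is tempered. Outside a finite set $S$ of places, they are the standard $L$-factors of $\theta_{19}(\pi_p)$.

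\begin{prop}\label{P:Rallis}
Let $\pi$ be cuspidal of weight $21/2$ and let $m\in\{19,21\}$. Suppose that $\Theta_{m-2}(\pi)=0$ and that $\theta_m(\pi_p)\neq0$ for every prime $p$. Then $\Theta_m(\pi)\neq0$ if and only if $L(s,\pi)$ does not vanish at $s_m=(m-18)/2$.
\end{prop}
\begin{proof}
The lift is cuspidal. For factorizable data, the Rallis inner product formula (\cite[\S10]{Ya} for $m=19$ and \cite[\S11]{GQT} for $m=21$) reads
\[\langle\theta(\varphi,f),\theta(\varphi',f')\rangle=C\cdot\Bigl(L(s,\pi)\prod_vZ^*_v(s;\varphi_v,\varphi_v',f_v,f_v')\Bigr)\Big|_{s=s_m}.\]
Here $C\neq0$, and $Z_v^*$ is the normalized doubling zeta integral, which is holomorphic at $s_m$ and equals $1$ for almost all $v$. It is also shown there that, for a prime $p$, the functional $Z^*_p(s_m)$ is non-zero exactly when $\theta_m(\pi_p)\neq0$.

Since $\pi_\infty$ is tempered, $Z^*_\infty(s_m;\varphi_\infty,\varphi_\infty,f_\infty,f_\infty)$ is a non-zero multiple of
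\begin{equation}\label{E:zeta}
Z_m=\int_{\mathrm{Sp}_{18}(\R)}\langle\omega_m(g)\varphi_\infty,\varphi_\infty\rangle\,\overline{\langle\pi_\infty(g)f_\infty,f_\infty\rangle}\,dg.
\end{equation}
This integral is positive by Proposition \ref{P:arch}(2), and the proposition follows.
\end{proof}

\subsection{The lift of $\Delta$}
Write the Hecke eigenvalue of $\Delta$ at $p$ as $p^{11/2}(\mu_p(p)+\mu_p(p)^{-1})$, where $\mu_p$ is an unramified character of $\Q_p^\times$. By Deligne's theorem, $\mu_p$ is unitary. The eigenvalue is an integer and $2p^{11/2}$ is not, so $\mu_p^2\neq1$.

\begin{thm}[Ikeda--Yamana]\label{T:IY}
There is an irreducible cuspidal representation $\pi$ of $\Mp_{18}(\A)$ of weight $21/2$ with $\pi_p\simeq(\mu_p\circ\det)\rtimes1$ for every prime $p$.
\end{thm}
This is \cite[Theorem 1.1]{IY} for the form $\Delta$ of weight $2\kappa=12$ and genus $9$. The lift has weight $\kappa+9/2$. The sign condition there holds because $\Delta$ has level one and $\kappa$ is even.

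\begin{proof}[Proof of Theorem A]
Let $\pi$ be as in Theorem \ref{T:IY}, and let $L(s,\Delta)$ be the classical Hecke $L$-series. By Proposition \ref{P:Ikeda}, the local lifts $\theta_{19}(\pi_p)$ are non-zero and
\[L^S(\tfrac12,\pi)=\prod_{j=2}^{10}L^S(j,\Delta).\]
For $j\geq7$, the value $L(j,\Delta)$ is given by an absolutely convergent Euler product and is non-zero. The functional equation gives the same conclusion for $2\leq j\leq5$. Finally, $L(6,\Delta)$ is a positive multiple of $\int_0^\infty\Delta(iy)y^5dy$, which is positive by the product expansion of $\Delta$. The omitted Euler factors have their poles on $\mathrm{Re}\,s=11/2$. Hence $L(s,\pi)$ does not vanish at $\frac12$.

By Lemma \ref{L:L2} and Proposition \ref{P:Rallis}, we have $\Theta_{19}(\pi)\neq0$. The tower property \cite{Ra} gives $\sigma=\Theta_{21}(\pi)\neq0$. Propositions \ref{P:Ikeda} and \ref{P:orbits} show that $\dim\sigma_f^K\geq\nu(d)$. The inequalities of the theorem now follow from Propositions \ref{P:lift} and \ref{P:reduction}(1).

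We have $\RH^{17}\neq0$ by \S\ref{SS:eps}, and $\RH^k=0$ for $k>17$ by \cite{Pe}. If $\RH^*$ were Gorenstein, then $\RH^8$ and $\RH^9$ would have the same dimension, which they do not. If $R^*(\cF_{2d})$ were Gorenstein with socle in codimension $17$, then $\epsilon$ would identify $R^{17}(\cF_{2d})$ with $\Q$. Any preimage of a non-zero element of $N^9$ would then lie in the kernel of the pairing, a contradiction.
\end{proof}

\subsection{Cuspidal lifts}
Let $\tau_1,\dots,\tau_9$ be distinct cuspidal representations of $\PGL_2(\A)$, and let $\phi$ be their formal sum. The members of the local packet of $\phi_v$ on $\Mp_{18}$ are indexed by the characters $\chi_v$ of the component group of $\phi_v$. By definition (\cite{AB}, \cite{GS}), the member indexed by $\chi_v$ is the theta lift of the representation with Vogan parameter $(\phi_v,\chi_v)$ of a special orthogonal group in $19$ variables, of the same discriminant as $V_{19}$.

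Let $a_i$ be the element of the component group given by the summand $\tau_i$. We use the following case of the main theorem of \cite{GI}.

\begin{thm}[Gan--Ichino]\label{T:GI}
Let $\chi_v$ be trivial for almost all $v$. The tensor product of the members indexed by the $\chi_v$ occurs in the discrete spectrum of $\Mp_{18}(\A)$ if and only if $\prod_v\chi_v(a_i)=\varepsilon(\frac12,\tau_i)$ for every $i$.
\end{thm}

\begin{proof}[Proof of Theorem B]
Let $\tau_i$ be generated by a newform of weight $k_i=22-2i$, chosen as follows. In the weights $20,18,16,12$ we take the cusp form of level one. In the weights $14,10,8,6,4$ we take newforms on $\Gamma_0(p_1),\dots,\Gamma_0(p_5)$ respectively, each with Atkin--Lehner eigenvalue $+1$.

In weight $k$ and level $p$, the number of such newforms is asymptotic to $(k-1)p/24$ as $p\to\infty$ (see \cite{Ma}). For suitable $c$ and $p_0$, there are thus at least $c\,p_1\cdots p_5$ choices of $\phi$. For each of them
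\begin{equation}\label{E:signs}
\varepsilon(\tfrac12,\tau_i)=(-1)^{k_i/2}=(-1)^{i-1}.
\end{equation}

Let $\pi_\infty$ be the holomorphic discrete series of weight $21/2$. By Proposition \ref{P:arch}(2), it has a non-zero lift to $\SO(18,1)$. By \cite{AB}, this lift is a discrete series with parameter $\phi_\infty$. Let $\chi_\infty$ be its character. We have $\chi_\infty(a_ia_{i+1})=-1$ exactly when the $i$-th long simple root is compact \cite[\S12]{GP}. All long roots of $\SO(18,1)$ are compact, so the nine signs $\chi_\infty(a_i)$ alternate. Their product is the normalized Hasse invariant of $V_{19,\R}$, which is $+1$ because $V_{19}$ is split at every prime. Therefore $\chi_\infty(a_i)=(-1)^{i-1}$.

For each prime $p$, let $\pi_p$ be the member indexed by the trivial character. By \eqref{E:signs} and Theorem \ref{T:GI}, $\pi=\bigotimes_v\pi_v$ occurs in the discrete spectrum. It is tempered at every place by Deligne's theorem, and it is cuspidal because $\pi_\infty$ is tempered \cite{Wa}.

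The ramified local components of the $\tau_i$ are twists of the Steinberg representation by the non-trivial unramified quadratic character. Hence every $\pi_p$ is covered by Proposition \ref{P:generic}. In particular, $\theta_{19}(\pi_p)$ is non-zero and $\theta_{21}(\pi_p)$ has a non-zero vector fixed by $K_p$.

We have $L^S(s,\pi)=\prod_iL^S(s,\tau_i)$. Since $\varepsilon(\frac12,\tau_2)=-1$, the function $L(s,\pi)$ vanishes at $\frac12$. It does not vanish at $\frac32$. Applying Proposition \ref{P:Rallis} twice, we find that $\Theta_{19}(\pi)=0$ and $\sigma=\Theta_{21}(\pi)\neq0$. By Lemma \ref{L:L2}, $\sigma$ is cuspidal and $\sigma_f^K\neq0$.

By the theorem of Jacquet and Shalika, different choices of $\phi$ give non-isomorphic representations $\sigma$. The cusp forms $\eta_w$ of Proposition \ref{P:lift} therefore span a space of dimension at least $c\,p_1\cdots p_5$, and Proposition \ref{P:reduction} gives the two bounds. The last assertions follow because almost every integer has five simple prime factors greater than $p_0$, and because we may take $d=p_1\cdots p_5$.
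\end{proof}

\section{The calculations of the local theta lifts}\label{S:local}
\subsection{The infinite place}
Let $\pi_\infty$ be the holomorphic discrete series of weight $21/2$.

\begin{prop}\label{P:arch}
\begin{enumerate}
\item We have $\theta_{17}(\pi_\infty)=0$.
\item For $m\in\{19,21\}$, the integral $Z_m$ in \eqref{E:zeta} converges and is positive. In particular $\theta_m(\pi_\infty)\neq0$.
\item The map $\omega_{21,\infty}\to\pi_\infty\ot\theta_{21}(\pi_\infty)$ sends $\varphi_\infty$ to $f_\infty\ot w_\infty$, where $w_\infty$ is a non-zero vector of $K_\infty$-type $(2,\dots,2)\boxtimes\one$.
\end{enumerate}
\end{prop}
\begin{proof}
By \cite{KV}, the lift of a representation of the compact group $\mathrm O(17)$ has lowest type $\det^{17/2}\ot\kappa$, where $\kappa$ is given by a partition whose first two columns have total length at most $17$. For $\pi_\infty$ we would need the partition $(2^9)$, for which this length is $18$. This proves (1).

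Let $(r,s)$ be the signature of $V_m$, so that $r-s=17$. By \eqref{E:test}, $\varphi_\infty$ is the tensor product of a lowest weight vector of scalar weight $r/2+2$ on $V_+^9$ and a highest weight vector of weight $-s/2$ on $V_-^9$. Its weight is $21/2$. The integrand in \eqref{E:zeta} is thus bi-invariant under the maximal compact subgroup.

Consider an element of the split torus with Cartan coordinates $t_1,\dots,t_9$. On it, the matrix coefficient of a unit lowest (resp.\ highest) weight vector of scalar weight $k$ (resp.\ $-k$) equals $\prod_i(\cosh t_i)^{-k}$. The integrand is therefore
\[\|\varphi_\infty\|^2\prod_{i=1}^9(\cosh t_i)^{-(m+25)/2}.\]
Let $\mathfrak D$ be the bounded domain of complex symmetric $9\times9$ matrices $z$ with $1-z\bar z>0$. On $\mathfrak D$ we have $\prod_i(\cosh t_i)^{-2}=\det(1-z\bar z)$, and the invariant measure is $\det(1-z\bar z)^{-10}dz$. For a suitable Haar measure we obtain
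\[Z_m=\|\varphi_\infty\|^2\int_{\mathfrak D}\det(1-z\bar z)^{(m-15)/4}\,dz,\]
which is finite and positive.

For arbitrary vectors finite under the maximal compact subgroup, the integrand is $O(\prod_i(\cosh t_i)^{-(m+21)/2})$, which is still integrable. The integral thus gives a non-zero invariant functional on $\omega_{m,\infty}\ot\overline{\pi_\infty}$. This proves (2).

The types of $\pi_\infty$ have highest weights $(\frac{17}2+b_1,\dots,\frac{17}2+b_9)$ with all $b_i\geq2$. The degree of such a type in the sense of Howe is $\sum_ib_i$, so $\det^{21/2}$ has minimal degree. By \cite{Ho}, the map in (3) is then non-zero on the space of joint harmonics of type $\det^{21/2}$. This space is irreducible under $\mathrm O(19)\times\mathrm O(2)$, and $\varphi_\infty$ is a highest weight vector in it, of weight $(2,\dots,2)\boxtimes\one$. This proves (3).
\end{proof}

\subsection{Finite places: preliminary}
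We fix a prime $p$, possibly $p=2$.

\begin{lm}\label{L:induction}
Let $m\in\{19,21\}$. Let $\rho$ be an irreducible unitary representation of $\GL_j(\Q_p)$ whose cuspidal support consists of characters $\mu|\cdot|^n$ with $\mu$ unitary and $n\in\Z$. Let $\pi_0$ be a genuine irreducible unitary representation of $\Mp_{18-2j}(\Q_p)$ with $\sigma_0=\theta_{m-2j}(\pi_0)\neq0$. If $\rho\rtimes\sigma_0$ is irreducible, then it is the theta lift of every irreducible constituent $\pi_p$ of $\rho\rtimes\pi_0$.
\end{lm}
\begin{proof}
Let $J$ be the normalized Jacquet module of $\omega_{m,p}$ along the stabilizer of an isotropic $j$-plane in $V_m$. By Kudla (\cite{Ku}, \cite[Chapter 3]{MVW}), $J$ has a filtration with graded pieces $J_0,\dots,J_j$. The piece $J_j$ is a submodule. It is parabolically induced on the metaplectic side from $\cS(\GL_j(\Q_p))\ot\omega_0$, where $\omega_0$ is the Weil representation of the smaller dual pair.

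The unitary representations $\rho\rtimes\pi_0$ and $\rho^\vee\rtimes\pi_0$ are semisimple and have the same constituents. Hence $J_j$ has $\rho\ot\sigma_0\ot\pi_p$ as a quotient.

For $k<j$, the action of $\GL_j$ on $J_k$ is induced from $\GL_{j-k}\times\GL_k$, and $\GL_{j-k}$ acts by a character. Because $m$ is odd, the cuspidal support of this character has real exponents in $\frac12+\Z$. Some element $z$ of the Bernstein centre of $\GL_j(\Q_p)$ therefore annihilates $J/J_j$ and acts as the identity on $\rho$.

Composing $z:J\to J_j$ with the above quotient map, we get a non-zero map $J\to\rho\ot\sigma_0\ot\pi_p$. The lemma follows from Frobenius reciprocity and Howe duality.
\end{proof}

\subsection{Finite places: the degenerate principal series}
\begin{prop}\label{P:Ikeda}
Let $\mu$ be an unramified unitary character with $\mu^2\neq1$, and let $\pi_p$ be an irreducible constituent of $(\mu\circ\det)\rtimes1$. Then
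\[\theta_{19}(\pi_p)=(\mu\circ\det)\rtimes\one_1,\qquad\theta_{21}(\pi_p)=(\mu\circ\det)\rtimes\one_3.\]
\end{prop}
\begin{proof}
We apply Lemma \ref{L:induction} with $j=9$. It remains to see that the two induced representations are irreducible.

They embed in the principal series attached to $(\mu|\cdot|^{-4},\dots,\mu|\cdot|^4)$ and $(\mu|\cdot|^{-4},\dots,\mu|\cdot|^4,|\cdot|^{-1/2})$ respectively. Since $\mu^2\neq1$, these characters have trivial stabilizer in the Weyl group. The inducing character thus occurs only once in the Jacquet module of the induced representation, whose endomorphisms are therefore scalars. A unitary representation of finite length with this property is irreducible.
\end{proof}

\begin{prop}\label{P:orbits}
Let $\sigma_f=\bigotimes_p(\mu_p\circ\det)\rtimes\one_3$, where the $\mu_p$ are unramified. Then $\dim\sigma_f^K\geq\nu(d)$.
\end{prop}
\begin{proof}
Let $P_p\subset G(\Q_p)$ be the stabilizer of an isotropic $9$-plane. The inducing character and the modulus character are trivial on every compact subgroup of $P_p$. The dimension of the space of $K_p$-fixed vectors is therefore the number of $K_p$-orbits of isotropic $9$-planes $I\subset V\ot\Q_p$.

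Put $\Lambda=\Lambda_d\ot\Z_p$. The index $[I\cap\Lambda^\vee:I\cap\Lambda]$ is an invariant of the orbit. Let $e$ be a power of $p$ with $e^2\mid d$. Let $u,u'$ be the standard basis of one copy of $U$, and let $w$ generate $\langle2d\rangle$. The vector
\[v=eu-(d/e)u'+w\]
is primitive and isotropic, and $(v,\Lambda)=e\Z_p$. Adjoin to $v$ an isotropic $8$-plane in the split space $(U\oplus E_8^2)\ot\Q_p$. Since $U\oplus E_8^2$ is unimodular, the resulting $9$-plane has index $e$. Taking the product over $p$, we obtain the bound.
\end{proof}

\subsection{Finite places: the generic representations}
Let $\rho$ be the representation of $\GL_j(\Q_p)$ induced from unramified unitary characters $\mu_1,\dots,\mu_j$. We consider two cases.
\begin{enumerate}
\item[(a)] $j=9$ and $\tau_0=\one_1$.
\item[(b)] $j=8$, the prime $p$ is odd and divides $d$ exactly once, and $\tau_0$ is the Steinberg representation of $\SO_3=\PGL_2$ twisted by the non-trivial unramified quadratic character.
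\end{enumerate}
In both cases every $\mu_i\rtimes\tau_0$ is irreducible. It is a unitary principal series of $\PGL_2$ in case (a), and is of type IIa in the tables of \cite{RS} in case (b). By \cite{Go}, the $R$-group is trivial, so $\rho\rtimes\tau_0$ is irreducible, tempered and generic. It is the member of its Vogan packet indexed by the trivial character.

\begin{prop}\label{P:generic}
Let $\pi_p$ be the representation of $\Mp_{18}(\Q_p)$ with $\theta_{19}(\pi_p)=\rho\rtimes\tau_0$. Then $\theta_{21}(\pi_p)$ has a non-zero vector fixed by $K_p$.
\end{prop}
\begin{proof}
Let $\pi_0$ be the representation of $\Mp_{18-2j}(\Q_p)$ with $\theta_{19-2j}(\pi_0)=\tau_0$. By Lemma \ref{L:induction} and the bijection of \cite{GS}, $\pi_p$ is a constituent of $\rho\rtimes\pi_0$.

The next lift $\sigma_0=\theta_{21-2j}(\pi_0)$ is unitary, and it is the Langlands quotient of $|\cdot|^{1/2}\rtimes\tau_0$. Indeed, it is $\one_3$ in case (a), and it is the Saito--Kurokawa representation attached to $\tau_0$ in case (b) (see \cite{Ga}). Hence $\rho\rtimes\sigma_0$ is a quotient of
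\[(\rho\times|\cdot|^{1/2})\rtimes\tau_0\simeq|\cdot|^{1/2}\rtimes(\rho\rtimes\tau_0),\]
where we have used the irreducibility of $\rho\times|\cdot|^{1/2}$. The right-hand side is a standard module and has a unique irreducible quotient. Since $\rho\rtimes\sigma_0$ is unitary, it is irreducible. By Lemma \ref{L:induction}, we obtain $\theta_{21}(\pi_p)=\rho\rtimes\sigma_0$.

Write $\Lambda_d\ot\Z_p=U^j\oplus\Lambda_0$, and let $P$ be the stabilizer of the standard isotropic $j$-plane in $U^j$. The image of $P\cap K_p$ in the Levi quotient lies in $\GL_j(\Z_p)\times\SO(\Lambda_0)$. It suffices to find a non-zero vector of $\rho\ot\sigma_0$ fixed by this group, for it extends to a $K_p$-fixed function supported on $PK_p$. The representation $\rho$ is spherical, so this settles case (a).

In case (b) we have $\Lambda_0=U^2\oplus\langle2d\rangle$. Under $\SO_5\simeq\mathrm{PGSp}_4$, the group $\SO(\Lambda_0)$ is generated by the paramodular group of level $p$ and its Atkin--Lehner element. The representation $\sigma_0$ is of type Vb. By the tables in \cite[Appendix A]{RS}, it has a line of paramodular vectors of level $p$. The Atkin--Lehner element acts on this line by $\varepsilon(\frac12,\sigma_0)=\varepsilon(\frac12,\tau_0)=1$, as required.
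\end{proof}

\end{document}
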